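\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newenvironment{Proof}{\noindent{\bf Proof.} }{\hfill$\Box$\medskip}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\centerline{\Large The wake and the Mach waves in steady plane flows}
\smallskip
\centerline{\Large of a rarefied gas past a body}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Abstract.}
We study the stationary Boltzmann equation for hard spheres outside a plane body in a uniform stream. For every positive Mach number other than one we construct a flow past a convex body which is small compared with the mean free path. We then determine the far field of all flows in the scale-critical decay class, with no restriction on the size or shape of the body. It consists of a Gaussian wake and, in the supersonic case, of two Burgers waves on the Mach lines. Their strengths are given by the force and the heat transfer. At Mach number one we find an obstruction of the type of the Stokes paradox. The proofs treat the direction of the stream as \emph{time}.

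\section{Introduction}

We consider a rarefied gas flowing steadily past an infinite cylinder:
\begin{align}
\bar v\cdot\nabla_xF&=Q(F,F)&&\text{in }\Omega\times\R^3,\label{B1}\\
F&=M_\vartheta(v)\int_{\bar u\cdot n<0}F(x,u)|\bar u\cdot n|\,du&&\text{for }x\in\partial\Omega,\ \bar v\cdot n>0,\label{B2}\\
F&\to M&&\text{as }|x|\to\infty.\label{B3}
\end{align}
Here $\Omega\subset\R^2$ is an exterior domain, $n$ is the unit normal pointing into the gas, $\bar v=(v_1,v_2)$, and
\[
Q(F,F)=\int_{\R^3}\int_{S^2}|(v-u)\cdot\omega|\{F(v')F(u')-F(v)F(u)\}\,d\omega\,du,
\]
with $v'=v-((v-u)\cdot\omega)\omega$ and $u'=u+v-v'$. The Maxwellians of the stream and of the wall are
\[
M=(2\pi)^{-3/2}e^{-|\xi|^2/2},\quad \xi=v-ce_1,\qquad M_\vartheta=(2\pi\vartheta^2)^{-1}e^{-|v|^2/2\vartheta}.
\]
The stream has speed $c>0$, the speed of sound is $c_s=\sqrt{5/3}$, and the mean free path is of order one.

The basic results on this exterior problem are due to Ukai and Asano \cite{UA1,UA2}. They proved existence and stability in dimension at least three and for small $c$; see also \cite{UYZ}. Esposito, Guo and Marra \cite{EGM} and Guo and Jung \cite{GJ} treated three-dimensional flows at small Mach and Knudsen numbers. Steady problems at large Knudsen numbers and in unbounded domains were studied by Maslova \cite{Ma1,Ma2}. To our knowledge no existence theorem for supersonic flow past a plane body has been published.

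The plane is a special case already for the incompressible Navier--Stokes equations. There Finn and Smith \cite{FS} constructed slow flows, and Smith \cite{Sm} showed that flows in a certain decay class, called physically reasonable, have the linear Oseen far field. For a supersonic gas the far field is expected to remain nonlinear: the formal analysis of Chong and Sirovich \cite{CS} leads to the Burgers equation along the Mach lines. The corresponding diffusion waves in one-dimensional evolution problems with small data are well understood \cite{Liu,Ka,LY}. We know of no proof for a steady flow, in which molecules also travel upstream and there is no initial value problem to solve.

In this paper we address both questions. We use the directional method of Konieczny and Mucha \cite{KM}, which is related to earlier work of Wittwer \cite{Wi}. The coordinate along the stream is regarded as time, $x=(t,y)$, and the Fourier transform is taken in $y$. Solutions are measured with the parabolic weight $1+|t|k_2^2$, and their products with the weight $|t|^{1/2}$. Such norms do not see the direction in which a wave travels. They therefore control Mach waves as well as the wake.

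Writing $F=M+\sqrt Mf$ turns (\ref{B1}) into
\begin{equation}\label{eqf}
\bar v\cdot\nabla f+Lf=\Gamma(f,f),
\end{equation}
where $L=\nu-K$ is the linearized collision operator and $\nu(v)\simeq\la v\ra=(1+|v|^2)^{1/2}$. We denote by $(\cdot,\cdot)$ the pairing of $L^2(dv)$ and put $w=\la v\ra^5$.

\begin{Definition}
Let $H=L^2(\nu\,dv)$, $H_*=L^2(\nu^{-1}dv)$ and $S_j=(j,j+1)\times\R$ for $j\in\mathbb Z$. The spaces $\X$ and $\Y_\sigma$ have the norms
\[
\|f\|_\X=\sup_j\la j\ra^{1/4}\|f\|_{L^2(S_j;H)},\qquad \|q\|_{\Y_\sigma}=\sup_j\la j\ra^{\sigma}\|q\|_{L^1(S_j;H_*)}.
\]
The space $\X_*$ is defined as $\X$, with $H_*$ in place of $H$. A distributional solution of (\ref{eqf}) in an exterior domain is \emph{physically reasonable} (PR) if $wf$ is bounded and $f$, extended by zero, belongs to $\X$.
\end{Definition}

A PR solution is Lipschitz along almost every characteristic, which defines its traces. The exponent $1/4$ is critical: at this rate the quadratic term has the same size at infinity as the linear ones.

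For a collision invariant $\psi\in\operatorname{span}\{1,v,|v|^2\}$ let
\[
m(\psi)=\oint\int(\bar v\cdot n)\,\psi F\,dv\,dl
\]
be the outward flux through a curve around the body. It does not depend on the curve. For an impermeable body $m(1)=0$. The drag, the lift and the heat received are $\mathcal D=-m(v_1)$, $\mathcal L=-m(v_2)$ and $\mathcal E=-m(|v|^2/2)$. If $c>c_s$, we put
\[
\lambda_c=\frac{c_s}{\sqrt{c^2-c_s^2}},\qquad e_\pm=\Big(-\frac{c_s}c,\pm\sqrt{1-\frac{c_s^2}{c^2}},0\Big),\qquad \psi_\pm=c_s\,\xi\cdot e_\pm+\frac{|\xi|^2}3.
\]
The Mach lines are $y=\pm\lambda_ct$. Our first result is the following.

\begin{Theorem}\label{T1}
Let $\mathcal O$ be a bounded convex $C^1$ domain, $0<\vartheta<2$, $c>0$ and $c\ne c_s$. There are $\eps_0,C>0$ such that for $\eps\le\eps_0$ problem (\ref{B1})--(\ref{B3}) in $\Omega=\R^2\setminus\eps\overline{\mathcal O}$ has exactly one nonnegative solution with
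\begin{equation}\label{bounds}
\|wf\|_\infty\le C,\qquad\|f\|_\X\le C\eps^{1/8}.
\end{equation}
Its drag is positive. If $c>c_s$, then also $m(\psi_+)+m(\psi_-)>0$.
\end{Theorem}

Near the body $f$ is not small. We therefore split the problem into a transport problem, which contains the boundary condition, and a linearized problem in the whole plane, and apply the Banach fixed point theorem.

To describe the far field, let $\Psi_0=\{\xi_1,\xi_3,|\xi|^2-5\}$, let $\Psi_{\pm\lambda_c}=\{\psi_\pm\}$ if $c>c_s$, and let $\Psi_\lambda$ be empty for all other $\lambda\in\R$. For $\psi\in\Psi_\lambda$ put $r=\psi\sqrt M$, $V=v_2-\lambda v_1$ and
\[
\mathsf a=(v_1r,r),\qquad\mathsf b=\frac12\int V\psi^3M\,dv,\qquad\mathsf d=(L^{-1}(Vr),Vr).
\]
We shall see that $\mathsf a,\mathsf d>0$, that $\mathsf b=0$ for $\lambda=0$, and that $\mathsf b\neq0$ on the Mach lines. Let $E(s,z)$ be the heat kernel with diffusivity $\mathsf d/\mathsf a$, extended by zero to $s<0$. Define $U_\psi=m(\psi)E/\mathsf a$ if $\mathsf b=0$, and otherwise
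\begin{equation}\label{HC}
U_\psi=-\frac{\mathsf d}{\mathsf b}\,\partial_z\log\Big(1+\big(e^{-\mathsf b\,m(\psi)/\mathsf{ad}}-1\big)\int_{-\infty}^zE(s,z')\,dz'\Big).
\end{equation}

\begin{Theorem}\label{T2}
Let $c>0$ and let $f$ be any PR solution. Then $\sup_vw|f(x,v)|\to0$ as $|x|\to\infty$. Moreover:
\begin{itemize}
\item[(i)] If $c\ne c_s$, then for every $\lambda\in\R$, as $T\to\infty$,
\[
T^{1/2}f(Ts,\lambda Ts+T^{1/2}z,\cdot)\longrightarrow\sum_{\psi\in\Psi_\lambda}U_\psi(s,z)\,\psi\sqrt M\quad\text{in }L^2_{loc}(\R^2;H).
\]
\item[(ii)] If $c=c_s$, then $m(|\xi|^2/3-c_s\xi_1)=0$.
\end{itemize}
\end{Theorem}

This theorem involves neither smallness nor a boundary condition. For an impermeable body
\[
m(\xi_1)=-\mathcal D,\qquad m(\psi_\pm)=\frac23(c\mathcal D-\mathcal E)+\frac{c_s^2}c\,\mathcal D\mp c_s\sqrt{1-\frac{c_s^2}{c^2}}\;\mathcal L.
\]
Hence the flows of Theorem \ref{T1} have a nontrivial wake and, if supersonic, at least one nontrivial Mach wave. In particular the exponent $1/4$ is sharp. Part (ii) reads $5c\mathcal D=2\mathcal E$, so a sonic PR flow past an insulated body has no drag. We do not obtain existence for bodies of arbitrary size, nor do we prove that (\ref{B3}) alone implies the PR property.

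The paper is organized as follows. Section 2 introduces the two auxiliary problems and gives the estimates for them. Section 3 contains the proofs of the theorems. The technical lemmas, whose proofs use only the notation of Section 2, are collected in Section 4.

\section{Auxiliary systems}

Let
\begin{align*}
\Gamma^+(f,g)&=\iint|(v-u)\cdot\omega|\sqrt{M(u)}\,f(v')g(u')\,d\omega\,du,\\
Nf&=2\pi\int|v-u|\sqrt{M(u)}\,f(u)\,du.
\end{align*}
The form $\Gamma^+$ is symmetric (Lemma \ref{Lcoll}), and
\[
\Gamma(f,g)=\Gamma^+(f,g)-\tfrac12(fNg+gNf),\quad\nu=N\sqrt M,\quad Kf=2\Gamma^+(\sqrt M,f)-\sqrt MNf.
\]
We use the following classical facts \cite{Gr,Gl}.
\begin{itemize}
\item $K$ is symmetric and compact on $L^2$. It maps $L^2$ to $L^\infty$, and $\la v\ra^{-j}L^\infty$ to $\la v\ra^{-j-1}L^\infty$ for $j\ge0$.
\item $\ker L=\operatorname{span}\{1,v,|v|^2\}\sqrt M$. If $P$ is the orthogonal projection onto $\ker L$, then $P\Gamma=0$ and $\|(I-P)f\|_H^2\le C(Lf,f)$.
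\item For $k\in\R^2$ the symmetric operator $P(k\cdot\bar v)P$ on $\ker L$ has the eigenvalues $ck_1$ (triple) and $ck_1\pm c_s|k|$.
\end{itemize}

The first auxiliary problem is for \textbf{transport near the body}. Given $h$ and $a$, we solve
\begin{equation}\label{P1}
\bar v\cdot\nabla f+(\nu+a)f=h\ \text{ in }\Omega,\qquad f=b+\mathcal Wf\ \text{ on }\partial\Omega\text{ for }\bar v\cdot n>0,
\end{equation}
where
\[
\mathcal Wf=\frac{M_\vartheta}{\sqrt M}\int_{\bar u\cdot n<0}\sqrt Mf\,|\bar u\cdot n|\,du,\qquad b=\mathcal W\sqrt M-\sqrt M.
\]
For $a=Nf$ and $h=Kf+\Gamma^+(f,f)$ this is (\ref{B1})--(\ref{B2}). The second one is the \textbf{linearized equation in the plane}:
\begin{equation}\label{P2}
\bar v\cdot\nabla g+Lg=q\quad\text{in }\R^2\times\R^3.
\end{equation}

\subsection{Derivation of the solution}

We begin with (\ref{P1}) and assume, as we may, that $\overline{\mathcal O}\subset B_1$ and $\eps\le1$. We have $\mathcal W\sqrt M=j_0M_\vartheta/\sqrt M$, where $j_0=\int(\bar u\cdot n)_-M\,du$ is bounded above, and below by some $j_*>0$. Since $\vartheta<2$, the function $wM_\vartheta/\sqrt M$ is bounded. Put $\varphi_0=\min(\sqrt M,j_*M_\vartheta/\sqrt M)$. Fix $a_0\in(0,1/2]$, $a_1\ge2$ and $\alpha>0$ so that, for all unit $e\in\R^2$,
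\begin{equation}\label{a0}
N(\varphi_01_{\{\bar v\cdot e>0\}})\ge2a_0\nu,\quad N(\sqrt M+\sup_x|b|)\le(a_1-1)\nu,\quad 2\alpha|\bar v|\le a_0\nu.
\end{equation}

Let $\nu+a\ge a_0\nu$. Let $\tau(x,v)\in(0,\infty]$ be the time at which the backward ray $x-s\bar v$ hits the body, and let $x_b=x-\tau\bar v$. Put $A(s)=\exp(-\int_0^s(\nu+a)(x-s'\bar v,v)\,ds')$. The solution is $f=f^0+\cT_ah$, where
\begin{align*}
f^0&=1_{\tau<\infty}A(\tau)\,b(x_b,v),\\
\cT_ah&=\int_0^\tau A(s)h(x-s\bar v,v)\,ds+1_{\tau<\infty}A(\tau)(\mathcal W\cT_ah)(x_b,v).
\end{align*}
The last formula is explicit, because by convexity $\tau=\infty$ for molecules arriving at the wall. The operator $\cT_a$ is positive. Moreover $\sqrt M+f^0$ is a convex combination of $\sqrt M$ and $\mathcal W\sqrt M$, so
\begin{equation}\label{pos0}
\sqrt M+f^0\ge\varphi_0.
\end{equation}
We set $f=0$ inside the body. We always choose Borel representatives for which pointwise bounds hold everywhere; a change of $h$ or $a$ on a null set affects $f$ and its traces only on null sets.

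In the whole plane let
\[
\cS h=\int_0^\infty e^{-\nu s}h(x-s\bar v,v)\,ds,
\]
and let $\cS_0$ be the same operator with $a_0\nu$ in the exponent. The effect of the body is recorded by
\begin{equation}\label{beta}
\beta=f-\cS(h-af).
\end{equation}

We turn to (\ref{P2}). By Lemma \ref{Lres} the resolvent $R(k)=(L+ik\cdot\bar v)^{-1}$ is controlled by the Lipschitz function
\[
D(k)=\min\{1,|k|^2+\Delta(k)\},\qquad\Delta(k)=\min_{\sigma\in\{0,\pm c_s\}}\big|ck_1+\sigma|k|\big|.
\]
For $c\ne c_s$ and $\mu\le1/4$ we have
\begin{equation}\label{rect}
\{D\le2\mu\}\subset\bigcup_{\lambda:\,\Psi_\lambda\ne\emptyset}\{|k_1+\lambda k_2|\le C\mu,\ |k_2|\le C\mu^{1/2}\}.
\end{equation}
Indeed, if $|\sigma|<c$, then $k_1\mapsto ck_1+\sigma|k|$ has slope at least $c-|\sigma|$ and vanishes at one of the points $-\lambda k_2$. If $|\sigma|>c$, its modulus is at least $(|\sigma|-c)|k|$.

Let $\mu$ run through $2^{-2},2^{-3},\dots$. Mollifying the indicator of $\{D\le\mu\}$ in $k_1$, we get $\theta_\mu$ equal to $1$ on $\{D\le\mu/2\}$ and to $0$ on $\{D\ge2\mu\}$, with $|\partial_{k_1}^j\theta_\mu|\le C\mu^{-j}$. We look for the solution in the form
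\begin{equation}\label{dec}
g=g_{\rm hi}+\sum_\mu g_\mu.
\end{equation}
Here $g_{\rm hi}$ is obtained from $q$ by the multiplier $(1-\theta_{1/4})R$. With the hat denoting the Fourier transform in $y$ only,
\begin{align*}
\hat g_\mu(t,k_2)&=\int G_\mu(t-s,k_2)\,\hat q(s,k_2)\,ds,\\
G_\mu(t,k_2)&=\frac1{2\pi}\int e^{ik_1t}(\theta_\mu-\theta_{\mu/2})R(k)\,dk_1.
\end{align*}

\subsection{Main estimates}

For functions of $v$ we use the norm
\[
[\varphi]=\sup_v\nu(v)^{-1/2}\|\varphi\|_{L^4(B_1(v))}.
\]
If $\varphi$ depends also on $x$, then $[\varphi]$ is a function of $x$. Let $\Sigma$ be the set of $(x,v)$ such that $x-s\bar v\in\overline B_\eps$ for some $s\ge0$. Put
\[
\eta=\eps^{1/8},\quad\chi=e^{-\alpha|x|}1_\Sigma,\quad\phi=1+|x|^{-1/8},\quad\varpi=(\nu/|\bar v|)^{1/8}.
\]
Note that $\chi\le1\le C\varpi$. We define
\[
\|h\|_\cH=\Big\|\frac{wh}{\nu\phi}\Big\|_\infty+\|h\|_{\X_*},\quad\|f\|_\cF=\Big\|\frac{wf}\varpi\Big\|_\infty+\|f\|_\X,\quad\|a\|=\Big\|\frac a\nu\Big\|_\infty,
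\]
and for $\delta\le1$
\[
\mathcal B=\{(h,a):\|h\|_\cH\le\delta,\ a_0\nu\le\nu+a\le a_1\nu\}.
\]
Constants are independent of $\eps$ and $\delta$.

\begin{Lemma}\label{Lplane}
Let $c\ne c_s$ and $q=q_0+q_1$ with $Pq_1=0$. Assume that
\[
\Theta=\|q\|_{\X_*}+\|q_0\|_{\Y_2}+\|q_1\|_{\Y_{1/2}}<\infty.
\]
Then (\ref{P2}) has exactly one solution $g=\cG q$ in $\X$. It is given by (\ref{dec}), and
\begin{gather}
\|g_\mu(t)\|_{L^2(\R;H)}+\mu^{-1/2}\|(I-P)g_\mu(t)\|_{L^2(\R;H)}\le\frac{C\Theta\,\mu^{1/4}}{(1+\mu|t|)^{1/2}},\label{low}\\
\|g_{\rm hi}\|_{L^2(S_j;H)}\le C\sum_l\la j-l\ra^{-2}\|q\|_{L^2(S_l;H_*)},\label{high}\\
\|g\|_\X\le C\Theta,\qquad\sup_x[wg]\le C\Theta+C\sup_x[w\cS|q|].\label{sup}
\end{gather}
\end{Lemma}

\begin{Proof}
The integrand of $G_\mu$ is supported where $D\simeq\mu$. By (\ref{rect}) this is a set of length at most $C\mu$ in $k_1$. Lemma \ref{Lres} and two integrations by parts give
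\[
\|G_\mu(t,k_2)\|_{H_*\to H}\le C(1+\mu|t|)^{-2}\,1_{\{|k_2|\le C\mu^{1/2}\}}.
\]
Each factor $I-P$, on the left or on the right, gains $\mu^{1/2}$. Since $\|\hat q(s,k_2)\|_{H_*}\le\|q(s)\|_{L^1(\R;H_*)}$, Plancherel's theorem bounds the left side of (\ref{low}) by
\[
C\Theta\sum_l(1+\mu|t-l|)^{-2}\big(\mu^{1/4}\la l\ra^{-2}+\mu^{3/4}\la l\ra^{-1/2}\big).
\]
The first part is at most $C\Theta\mu^{1/4}(1+\mu|t|)^{-1}$. The second is at most $C\Theta\mu^{1/4}(1+\mu|t|)^{-1/2}$. This proves (\ref{low}), and the sum of these bounds over $\mu$ is at most $C\Theta\la t\ra^{-1/4}$.

The multiplier $(1-\theta_{1/4})R$ and its first two $k_1$-derivatives are bounded. For $q$ supported in $S_l$, Plancherel's theorem therefore gives $\|\la t-l\ra^2g_{\rm hi}\|_{L^2}\le C\|q\|_{L^2}$. This yields (\ref{high}) and $\|g\|_\X\le C\Theta$. For such $q$ the partial sums of (\ref{dec}) solve (\ref{P2}) with right sides converging to $q$ in $L^2$. The general case follows by summing over $l$, as all our bounds converge absolutely.

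A solution in $\X$ of the homogeneous equation has Fourier transform supported at $k=0$, because $R$ is smooth elsewhere. It is thus a polynomial in $x$, and so it vanishes. In the same way $g=\cS(Kg+q)$.

The last estimate is an $L^2$--$L^\infty$ argument of the type used in \cite{Guo}. Let $m_0=\sup_x[w\cS|q|]$ and $g_1=\cS Kg=\cS K\cS q+\cS Kg_1$. After mollifying in $x$ we may assume that $g_1\in L^\infty_xL^2_v$. By (\ref{c1}) we have $w|\cS K\cS q|\le Cm_0$. Iterating the mapping properties of $K$, we then see that $wg_1$ is bounded. Again by (\ref{c1}),
\[
w|g_1|\le Cm_0+C\cS(\nu[wg_1]).
\]
With $m_1=\sup_x[wg_1]$ this gives $\|wg_1\|_\infty\le C(m_0+m_1)$. By Lemma \ref{Lav} it also gives
\[
m_1\le Cm_0+C\gamma(m_0+m_1)+C_\gamma\|g_1\|_\X.
\]
By (\ref{w2}), $\|g_1\|_\X\le C\Theta$. We take $\gamma$ small and remove the mollification.
\end{Proof}

\begin{Lemma}\label{Ltr}
For $(h,a)\in\mathcal B$ we have
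\[
w|f^0|\le C\chi,\qquad\|\cT_ah\|_\cF\le C\|h\|_\cH,\qquad w|\beta|\le C\chi\varpi.
\]
If $(\tilde h,\tilde a)\in\mathcal B$ and $d=\|h-\tilde h\|_\cH+\|a-\tilde a\|$, then
\begin{gather*}
\|f-\tilde f\|_\cF\le Cd,\qquad w|\beta-\tilde\beta|\le Cd\,\chi\varpi,\\
\sup_x[w(f-\tilde f)]\le C\|h-\tilde h\|_\cH+C(\eta+\delta)\|a-\tilde a\|.
\end{gather*}
\end{Lemma}

\begin{Proof}
By (\ref{a0}), $1_{\tau<\infty}A(\tau)\le C\chi$. This gives the bound for $f^0$ and
\begin{equation}\label{T}
w|\cT_ah|\le w\cS_0|h|+C\chi\sup_x[w\cS_0|h|].
\end{equation}
The bound for $\cT_ah$ follows from Lemma \ref{Lw} and $\|\chi/w\|_\X\le C\eta$, which is a consequence of (\ref{c1}) and (\ref{w1}). Next,
\[
f-\tilde f=\cT_a\big(h-\tilde h-(a-\tilde a)\tilde f\big).
\]
Here $\|\tilde f\|_\X\le C$ and $w\cS_0(\nu|\tilde f|)\le C\cS_0(\nu\chi)+C\delta\varpi$. The last expression is at most $C\varpi$, and its norm $[\cdot]$ is at most $C(\eta+\delta)$. So (\ref{T}) gives both bounds for $f-\tilde f$.

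From (\ref{beta}) we now get $w|\beta|\le C\varpi$ and $w|\beta-\tilde\beta|\le Cd\varpi$. Outside $B_\eps$ we have $\bar v\cdot\nabla\beta+\nu\beta=0$. Thus $\beta$ vanishes off $\Sigma$, and it decays like $e^{-\nu s}$ along rays leaving $B_\eps$. This supplies the factor $\chi$, for $\beta$ and for $\beta-\tilde\beta$.
\end{Proof}

Finally we put
\[
\mathcal K_1\beta=K\beta+K\cG K\beta,\qquad\mathcal K_2(f,f_*)=\Gamma^+(f,f_*)+K\cG\Gamma(f,f_*).
\]

\begin{Lemma}\label{Lnl}
Let $c\neq c_s$. If $w|\beta|\le\chi\varpi$, then $\|\mathcal K_1\beta\|_\cH\le C\eta$. Moreover
\[
\|\mathcal K_2(f,f_*)\|_\cH\le C\gamma\|f_*\|_\cF,
\]
where $\gamma=\|f\|_\cF$ in general, and $\gamma=\eta$ if $w|f|\le\chi$.
\end{Lemma}

\begin{Proof}
By (\ref{c1}), $\|Kg\|_\cH\le C\|g\|_\X+C\sup_x[wg]$. By Lemmas \ref{Lcoll} and \ref{Lw}, $K\beta$ has norm at most $C\eta$ in $\cH$ and in $\Y_2$, and $[w\cS|K\beta|]\le C\eta$. So the first claim follows from (\ref{sup}).

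For the second let $\|f_*\|_\cF=1$, so that $\|f_*(x)\|_H\le C[wf_*]\le C$. In both cases Lemma \ref{Lw} gives
\[
[wf]\le C\gamma\phi,\qquad\|f\|_\X\le C\gamma,\qquad[w\cS(\nu|f|)]\le C\gamma.
\]
By (\ref{c2}), $\Gamma^+(f,f_*)$ and $\Gamma(f,f_*)$ have norm at most $C\gamma$ in $\X_*$. By the Cauchy--Schwarz inequality on $S_j$ the same holds in $\Y_{1/2}$. By (\ref{c1}),
\[
w|\Gamma^+(f,f_*)|\le C\gamma\nu\phi,\qquad w|f_*Nf|\le C\gamma\nu\phi\varpi,\qquad|fNf_*|\le C\nu|f|.
\]
Hence $[w\cS|\Gamma(f,f_*)|]\le C\gamma([\varpi]+[\varpi^2]+1)\le C\gamma$. We conclude by (\ref{sup}) with $q_1=\Gamma(f,f_*)$.
\end{Proof}

\section{Main results}

\subsection{The proof of Theorem \ref{T1}}

\emph{The fixed point.} Given $(h,a)\in\mathcal B$, we take $f$ from (\ref{P1}) and $\beta$ from (\ref{beta}), and set
\[
h'=\mathcal K_1\beta+\mathcal K_2(f,f),\qquad a'=Nf.
\]
Split $f=f^0+\cT_ah$. Lemmas \ref{Ltr} and \ref{Lnl} give $\|h'\|_\cH\le C(\eta+\|h\|_\cH^2)$. Since $|N\cT_ah|\le C\delta\nu$, it follows from (\ref{a0}) and (\ref{pos0}) that $a_0\nu\le\nu+a'\le a_1\nu$ for small $\delta$. Using $\mathcal K_2(f,f)-\mathcal K_2(\tilde f,\tilde f)=\mathcal K_2(f+\tilde f,f-\tilde f)$, we also get
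\begin{align*}
\|h'-\tilde h'\|_\cH&\le C_1(\eta+\delta)\big(\|h-\tilde h\|_\cH+\|a-\tilde a\|\big),\\
\|a'-\tilde a'\|&\le C_1\|h-\tilde h\|_\cH+C_1(\eta+\delta)\|a-\tilde a\|.
\end{align*}
Fix $\delta$ small and then take $\eta$ much smaller. The map sends $\mathcal B$ into itself and is a contraction for the norm $\|h\|_\cH+\|a\|/(4C_1)$. Its fixed point satisfies $\|h\|_\cH\le C\eta$.

At the fixed point let $g=\cG(K\beta+\Gamma(f,f))$. Then $h=K\beta+Kg+\Gamma^+(f,f)$ and $a=Nf$, so
\[
f-\beta=\cS\big(Kg+K\beta+\Gamma(f,f)\big)=g.
\]
Therefore $h=Kf+\Gamma^+(f,f)$, and $F$ solves (\ref{B1})--(\ref{B2}). Lemma \ref{Ltr} gives $\|f\|_\X\le C\eta$ and $[wf]\le C$. Then $w|h|\le C\nu$, and $wf$ is bounded by (\ref{T}). Condition (\ref{B3}) follows from the first assertion of Theorem \ref{T2}.

\smallskip
\emph{The sign.} We estimate the negative part, in the spirit of \cite{AN}. The function $\varphi=\sqrt M+f$ satisfies $\varphi=\cT_a\Gamma^+(\varphi,\varphi)$ in $\Omega$. Hence $\varphi_-\le2\cT_a\Gamma^+(\varphi_+,\varphi_-)$. By (\ref{pos0}), $\varphi_-$ vanishes unless $v\in Z=\{C\eta\varpi>w\varphi_0\}$. So (\ref{c1}) and (\ref{T}) give
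\[
\|w\varphi_-\|_\infty\le C[1_Z]\,\|w\varphi_-\|_\infty.
\]
For any $\ell$ and small $\eta$ we have $Z\subset\{|v|>\ell\}\cup\{|\bar v|<1/\ell\}$. Thus $[1_Z]\to0$ as $\eps\to0$, and $\varphi_-=0$ for small $\eps$.

\smallskip
\emph{Uniqueness.} Let $F\ge0$ be a solution satisfying (\ref{bounds}). Put $a=Nf$ and $h=Kf+\Gamma^+(f,f)$, and define $\beta$ by (\ref{beta}). Then $w|f-\beta|\le C\cS(\nu[wf])$ and, as in Lemma \ref{Ltr}, $w|\beta|\le C\chi$. By Lemma \ref{Lav}, $\sup_x[w(f-\beta)]\to0$ as $\eps\to0$. Hence $\|h\|_\cH\le\delta$ for small $\eps$.

At each $x\in\Omega$ we have $\beta=0$ on a half-space of velocities, namely those whose backward rays move away from the body. Since $F\ge0$, (\ref{a0}) gives $\nu+a\ge a_0\nu$. Then $f=f^0+\cT_ah$, and $\nu+a\le a_1\nu$ as before. The uniqueness in Lemma \ref{Lplane} gives $f-\beta=\cG(K\beta+\Gamma(f,f))$. So $(h,a)$ is the fixed point.

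\smallskip
\emph{The fluxes.} For molecules arriving at the wall $w|f|\le C\eta\varpi$. Therefore $m(\psi)=\eps(m_0(\psi)+O(\eta))$, where $m_0$ is the flux of the collisionless flow:
\[
m_0(\psi)=\int_{\partial\mathcal O}j_0\int(\bar v\cdot n)_+\psi M_\vartheta\,dv\,dl-\int\psi\,\Pi M\,dv,\qquad\Pi(v)=\int_{\partial\mathcal O}(\bar v\cdot n)_-\,dl.
\]
The function $\Pi$ is convex, even and homogeneous of degree one. Hence $J=\int\Pi M\,dv=\int j_0\,dl>0$ is even and convex in $c$, and $I=dJ/dc=\int\xi_1\Pi M\,dv\ge0$. Integration by parts gives $\int|\xi|^2\Pi M\,dv=4J-cI$.

The mean velocity of the emitted molecules is a positive multiple of $n$. Also $\int j_0n_1\,dl\le0$, because $j_0$ is a decreasing function of $n_1$ and $\int n_1\,dl=0$. Consequently
\[
-m_0(\xi_1)\ge cJ,\qquad m_0(|\xi|^2)\ge(c^2-4)J.
\]
The first inequality gives positive drag. Since $\psi_++\psi_-=\frac23|\xi|^2-\frac{10}{3c}\xi_1$, we also get $m_0(\psi_++\psi_-)\ge\frac23(c^2+1)J>0$. \hfill$\Box$

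\subsection{The proof of Theorem \ref{T2}}

Multiply $f$ by a smooth function of $x$ which vanishes near the body and equals one near infinity. Calling the product $f$ again, we have
\begin{equation}\label{cut}
\bar v\cdot\nabla f+Lf=\Gamma(f,f)+q_0\quad\text{in }\R^2\times\R^3.
\end{equation}
Here $q_0$ has compact support in $x$, $w|q_0|\le C\nu$, and $\int(\psi\sqrt M,q_0)\,dx=m(\psi)$ for every collision invariant $\psi$. Constants may now depend on $f$.

\smallskip
\emph{Uniform decay.} From $f=\cS(Kf+\Gamma(f,f)+q_0)$ and (\ref{c1}) we get
\begin{equation}\label{ud}
w|f|\le C\cS(\nu[wf])+o(1)\quad\text{as }|x|\to\infty.
\end{equation}
Since $f\in\X$, its $L^2$ norm on $B_\ell(x)$ tends to zero as $|x|\to\infty$. So $[wf]\to0$ by Lemma \ref{Lav}. As $|\bar v|\le C\nu$, a second use of (\ref{ud}) gives $\sup_vw|f|\to0$.

\smallskip
\emph{Compactness.} Let $c\ne c_s$ and fix $\lambda$. For a function $u$ write $u^T(s,z)=T^{1/2}u(Ts,\lambda Ts+T^{1/2}z)$. For every interval $I$,
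\begin{equation}\label{resc}
\|f^T\|^2_{L^2(I\times\R;H)}=T^{-1/2}\int_{TI}\|f(t)\|^2_{L^2(\R;H)}\,dt\le C\int_I|s|^{-1/2}ds+CT^{-1/2}.
\end{equation}
We claim that every sequence $T\to\infty$ has a subsequence along which $f^T$ converges in $L^2_{loc}(\R^2;H)$ to a function with values in $\ker L$. By (\ref{resc}) it suffices to work in a compact set $\mathcal C\subset\{s\ne0\}$.

Lemma \ref{Lplane} applies to (\ref{cut}) and gives $f=f_{\rm hi}+\sum f_\mu$. By (\ref{c2}) and the uniform decay, $\|\Gamma(f,f)\|_{L^2(S_j;H_*)}=o(|j|^{-1/4})$. So $f_{\rm hi}^T\to0$ in $L^2(\mathcal C)$ by (\ref{high}). By (\ref{low}), $\sum\|(I-P)f_\mu(t)\|_{L^2}\le C\la t\ra^{-1/2}$, so this part is negligible too. Also by (\ref{low}), the terms with $\mu>\ell/T$ contribute at most $C\ell^{-1/4}$ in $L^2(\mathcal C)$. It remains to treat, for fixed $\ell$,
\[
u=\zeta(t/T)\,P\sum_{\mu\le\ell/T}f_\mu,
\]
where $\zeta$ is a positive Schwartz function whose Fourier transform has compact support.

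We have $\|u\|^2_{L^2(\R^2)}\le C_\ell T^{1/2}$. By (\ref{rect}), $u$ is a sum of at most three functions $u_{\lambda'}$ with the same bound and with spectrum in
\[
\{|k_1+\lambda'k_2|\le C_\ell/T,\ |k_2|\le C_\ell T^{-1/2}\}.
\]
If $\lambda'=\lambda$, then $u_{\lambda'}^T$ is bounded in $L^2$, has spectrum in a fixed compact set, and takes values in a finite-dimensional space. It is therefore precompact in $L^2(\mathcal C)$.

If $\lambda'\ne\lambda$, then on almost every line of slope $\lambda'$ Bernstein's inequality gives $\sup|u_{\lambda'}|^2\le C_\ell T^{-1}\int|u_{\lambda'}|^2dt$. Such a line stays in the region corresponding to $\mathcal C$ for a time at most $CT^{1/2}$. Hence $\|u^T_{\lambda'}\|^2_{L^2(\mathcal C)}\le C_\ell T^{-1/2}$. This proves the claim. By (\ref{resc}) any limit $\bar f$ satisfies $\|\bar f(s)\|_{L^2}\le C|s|^{-1/4}$.

\smallskip
\emph{The limit equation.} With $V=v_2-\lambda v_1$, equation (\ref{cut}) becomes
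\begin{equation}\label{eqT}
v_1\partial_sf^T+T^{1/2}V\partial_zf^T+TLf^T=T^{1/2}\Gamma(f^T,f^T)+Tq_0^T.
\end{equation}
The last term tends to $\delta_0\int q_0\,dx$, where $\delta_0$ is the Dirac mass at the origin. Applying $P$ and dividing by $T^{1/2}$, we get $\partial_zP(V\bar f)=0$. Hence $P(V\bar f)=0$.

On $\ker L$ the operator $PVP$ has the eigenvalues $-\lambda c$ (triple) and $-\lambda c\pm c_s\sqrt{1+\lambda^2}$. Its kernel is spanned by $\Psi_\lambda\sqrt M$. This is a direct check for $\lambda=0$. For $\lambda=\pm\lambda_c$ it follows from
\[
V=\pm\sqrt{1+\lambda_c^2}\,(\xi\cdot e_\pm-c_s),\qquad P\big(\xi\cdot e_\pm\,\psi_\pm\sqrt M\big)=c_s\psi_\pm\sqrt M.
\]
Thus $\bar f=\sum_{\psi\in\Psi_\lambda}\bar U_\psi\,\psi\sqrt M$ with scalar functions $\bar U_\psi$.

Let $\psi\in\Psi_\lambda$, $r=\psi\sqrt M$ and $p=L^{-1}(Vr)\in H$. Pairing (\ref{eqT}) with $T^{-1/2}p$ gives, in distributions,
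\[
T^{1/2}(Vr,f^T)\to(p,\Gamma(\bar f,\bar f))-\partial_z(Vp,\bar f).
\]
Pairing (\ref{eqT}) with $r$ then gives
\[
\partial_s(v_1r,\bar f)+\partial_z(p,\Gamma(\bar f,\bar f))-\partial_z^2(Vp,\bar f)=m(\psi)\delta_0.
\]

For $\lambda=0$ the function $p$ is odd in $\xi_2$ and $\bar f$ is even, so the quadratic term vanishes. The three equations decouple, by parity in $\xi_1$ and $\xi_3$ and because $\int\xi_1^2(|\xi|^2-5)M\,dv=0$. Here $\mathsf a=c(r,r)$.

For $\lambda=\pm\lambda_c$ we use the identity $\Gamma(r,r)=\frac12L(\psi^2\sqrt M)$ of \cite{BGL}, which is the second-order term of $Q(Me^{\gamma\psi},Me^{\gamma\psi})=0$ in $\gamma$. It gives $(p,\Gamma(r,r))=\mathsf b$. Computing the Gaussian moments, we find
\[
\mathsf a=\frac{10}3\Big(c-\frac{c_s^2}c\Big)>0,\qquad\mathsf b=\pm\frac{20}9c_s\sqrt{1+\lambda_c^2}.
\]
In all cases $\mathsf d>0$, since $Vr$ is nonzero and orthogonal to $\ker L$. So $U=\bar U_\psi$ satisfies
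\[
\mathsf a\,\partial_sU+\mathsf b\,\partial_z(U^2)-\mathsf d\,\partial_z^2U=m(\psi)\delta_0\ \text{ in }\R^2,\qquad\|U(s)\|_{L^2}\le C|s|^{-1/4}.
\]

\smallskip
\emph{Identification of the limit.} We have
\[
\mathsf aU(s)=m(\psi)E(s)-\mathsf b\int_{-\infty}^s\partial_zE(s-s')*U^2(s')\,ds'.
\]
Indeed, both sides are $O(|s|^{-1/4})$ in $L^2$, and their difference solves the heat equation in $\R^2$. This settles the case $\mathsf b=0$.

Let $\mathsf b\ne0$. By the usual bootstrap in this formula, $U(s)$ lies in all Sobolev spaces, locally uniformly for $s\ne0$. For $s<0$ its $L^2$ norm is nonincreasing and tends to zero at $-\infty$. So $U=0$ there. For $s>0$ define $W$ by
\[
\mathsf aW(s)=m(\psi)\int_{-\infty}^zE(s,z')\,dz'-\mathsf b\int_0^sE(s-s')*U^2(s')\,ds'.
\]
Then $\partial_zW=U$ and $\mathsf a\partial_sW+\mathsf b(\partial_zW)^2=\mathsf d\partial_z^2W$. The last integral is bounded by $C\int_0^s(s-s')^{-1/2}s'^{-1/2}ds'\le C$, and it is $O(s^{1/2})$ in $L^1$. Hence the Hopf--Cole transform $e^{-\mathsf bW/\mathsf d}$ is a bounded solution of the heat equation. Its initial value is $1$ for $z<0$ and $e^{-\mathsf b\,m(\psi)/\mathsf{ad}}$ for $z>0$. This gives (\ref{HC}). The limit does not depend on the subsequence, which proves (i).

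\smallskip
\emph{The sonic case.} Let $c=c_s$, $\psi_0=|\xi|^2/3-c_s\xi_1$, $r_0=\psi_0\sqrt M$ and $r_2=\xi_2\sqrt M$. Both $v_1r_0$ and $v_2r_0-cv_1r_2$ are orthogonal to $\ker L$. Write them as $Lp_1$ and $Lp_2$. The conservation laws for $r_0$ and $r_2$ give
\[
\partial_t^2(p_1,Lf)+\partial_t\partial_y(p_2,Lf)-c\,\partial_y^2(v_2r_2,f)=\partial_t(r_0,q_0)-c\,\partial_y(r_2,q_0).
\]
Substitute $Lf=\Gamma(f,f)+q_0-\bar v\cdot\nabla f$. Test with $t\,\zeta(t/T,y/T^{3/2})$, where $\zeta\in C_c^\infty$ equals one near the origin. For large $T$ the right side gives $-m(\psi_0)$. The left side is bounded by
\[
CT^{-1}\int\|f\|_H^2\,dx+CT^{-2}\int\|f\|_H\,dx,
\]
with integrals over $\{|t|\le CT,\ |y|\le CT^{3/2}\}$. These integrals are $O(T^{1/2})$ and $O(T^{3/2})$. Letting $T\to\infty$ gives (ii). \hfill$\Box$

\section{Main Lemmas}

The first lemma replaces the explicit Oseen kernel used in \cite{KM}.

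\begin{Lemma}\label{Lres}
For $k\ne0$ the operator $L+ik\cdot\bar v:H\to H_*$ is invertible. For $j=0,1,2$ and $f=\partial_{k_1}^jR(k)q$,
\[
D^{1/2}\|Pf\|_H+\|(I-P)f\|_H\le CD^{-j}\big(\|q\|_{H_*}+D^{-1/2}\|Pq\|_{H_*}\big).
\]
\end{Lemma}

\begin{Proof}
Multiplication by $v_i$ is bounded from $H$ to $H_*$. Let $f\in H$, $q=(L+ik\cdot\bar v)f$ and $f^\perp=(I-P)f$. Put
\[
X=D^{1/2}\|Pf\|+\|f^\perp\|,\qquad Y=\|q\|+D^{-1/2}\|Pq\|.
\]
Pairing with the complex conjugate of $f$ and taking real parts gives $\|f^\perp\|^2\le CXY$.

Multiplication by $k\cdot\bar v/|k|$ is injective on $\ker L$, uniformly in $k$ by compactness. So the equation gives
\[
|k|\,\|Pf\|\le C\|q\|+C(1+|k|)\|f^\perp\|.
\]
Its projection onto $\ker L$ gives
\[
\Delta(k)\|Pf\|\le C\|Pq\|+C|k|\,\|f^\perp\|.
\]
If $|k|\le1$, we add $|k|$ times the first inequality to the second and use $|k|\le D^{1/2}$. If $|k|\ge1$, then $D=1$ and we use the first inequality alone. In both cases $D^{1/2}\|Pf\|\le CY+C\|f^\perp\|$. Hence $X\le CY$.

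The operator is a compact perturbation of the isomorphism $\nu+ik\cdot\bar v$, so injectivity implies invertibility. For the derivatives we use $\partial_{k_1}R=-iRv_1R$. The quantity $Y$ for $v_1f$ is at most $CD^{-1}$ times the quantity $X$ for $f$.
\end{Proof}

Estimate (\ref{c2}) below goes back to \cite{GPS}.

\begin{Lemma}\label{Lcoll}
The form $\Gamma^+$ is symmetric, and
\begin{gather}
w|\Gamma^+(f,g)|\le C\nu[wf][wg],\quad w|Kf|+|Nf|\le C\nu[wf],\quad\|f\|_H\le C[wf],\label{c1}\\
\|\Gamma^+(f,g)\|_{H_*}+\|fNg\|_{H_*}\le C\|f\|_H\|g\|_H.\label{c2}
\end{gather}
\end{Lemma}

\begin{Proof}
In Carleman's variables $v'=v+z$, $u'=v+z'$, $u=v+z+z'$, the measure $|(v-u)\cdot\omega|\,d\omega\,du$ becomes $2|z|^{-1}dz$ times area measure on $\{z'\perp z\}$. This equals $2\delta(z\cdot z')\,dz\,dz'$, which is symmetric in $z$ and $z'$.

We have $w(v)\le Cw(v')+Cw(u')$ and $w(u')^{-1}\le Cw(u)/w(z)$. The integral of $w\sqrt M$ over any plane is bounded by a constant. Therefore
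\[
w\,\Gamma^+\Big(\frac{\varphi^2}w,\frac1w\Big)(v)\le C\int\frac{\varphi^2(v')}{|v'-v|}\Big(\frac1{w(v'-v)}+\frac1{w(v')}\Big)dv'.
\]
By the Cauchy--Schwarz inequality on unit cubes, this is at most
\[
C[\varphi]^2\sum_{j\in\mathbb Z^3}\la j\ra\big(\la j-v\ra^{-6}+\la j\ra^{-5}\big)\le C\nu(v)[\varphi]^2.
\]
The Cauchy--Schwarz inequality in the collision integral and the symmetry now give the first bound in (\ref{c1}). Summation over cubes gives $\|f\|_H\le C[wf]$. Clearly $|Nf|\le C\nu\|f\|_{L^2}$. The bound for $K$ follows from its formula.

Finally
\[
|\Gamma^+(f,g)|^2\le\nu\iint|(v-u)\cdot\omega|\,|f(v')g(u')|^2\,d\omega\,du.
\]
We divide by $\nu$, integrate in $v$, and pass to the variables $v',u'$. Since $|v-u|\le C\nu(v)\nu(u)$, we obtain (\ref{c2}).
\end{Proof}

\begin{Lemma}\label{Lw}
The following estimates hold:
\begin{gather}
[\varpi]+[\varpi^2]\le C,\qquad[\chi\varpi]\le C\eta|x|^{-1/8}e^{-\alpha|x|},\label{w1}\\
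\cS_0(\nu\phi)\le C\varpi,\qquad[\cS_0(\nu\chi)]\le C\eta,\qquad\|\cS_0h\|_\X\le C\|h\|_{\X_*}.\label{w2}
\end{gather}
The last three also hold for $\cS$.
\end{Lemma}

\begin{Proof}
We have $\|\varpi\|_{L^8(B_1(v))}\le C\nu(v)^{1/8}$. Let $\rho=\min(1,\eps/|x|)$. If $(x,u)\in\Sigma$, then $|\bar u\cdot e|\le\rho|\bar u|$ for a unit vector $e\perp x$. So such $u$ occupy a part of $B_1(v)$ of measure at most $C\rho\nu(v)$. H\"older's inequality gives $[1_\Sigma\varpi]\le C\rho^{1/8}$ and (\ref{w1}).

For some $s_0\in\R$ we have $|x-s\bar v|\ge|\bar v||s-s_0|$ for all $s$. This gives the first bound in (\ref{w2}). If $(x-s\bar v,v)\in\Sigma$ with $s\geq0$, then $(x,v)\in\Sigma$ and $s|\bar v|\le|x|+\eps$. Hence
\[
\cS_0(\nu\chi)\le C1_\Sigma\min\Big(1,\frac{\nu(|x|+\eps)}{|\bar v|}\Big)\le C(|x|+\eps)^{1/8}1_\Sigma\varpi.
\]
The second bound follows, as $(|x|+\eps)\rho\le2\eps$. Finally, by (\ref{a0}) and Minkowski's inequality,
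\[
\|e^{-\alpha|t-j|}\cS_0h(\cdot,v)\|_{L^2(\R^2)}\le C\nu^{-1}\|e^{-\alpha|t-j|}h(\cdot,v)\|_{L^2(\R^2)}.
\]
This implies the third bound. The last assertion follows from $|\cS h|\le\cS_0|h|$.
\end{Proof}

\begin{Lemma}\label{Lav}
For every $\gamma>0$ there are $C_\gamma$ and $\ell$ such that, whenever $w\varphi$ is bounded,
\[
\big[\cS(\nu[w\varphi])\big](x)\le\gamma\|w\varphi\|_\infty+C_\gamma\|\varphi\|_{L^2(B_\ell(x);H)}.
\]
\end{Lemma}

\begin{Proof}
For a bounded function $u$ of $v$ and any $\gamma'>0$ there is $\varrho$ such that
\begin{equation}\label{int}
[u]\le\gamma'\|u\|_\infty+C_{\gamma'}\|u\|_{L^2(B_\varrho)}.
\end{equation}
Indeed, the factor $\nu^{-1/2}$ is small for large $v$, and for the remaining $v$ we interpolate $L^4$ between $L^2$ and $L^\infty$.

Normalize $\|w\varphi\|_\infty=1$ and let $Z=[w\varphi]\le C$. We apply (\ref{int}) to $u=\cS(\nu Z)(x,\cdot)$, which is at most $C$. For $|v|\le\varrho$, the times $s\notin[s_0,1/s_0]$ contribute at most $C_\varrho s_0$ to $u$. For the other times the substitution $x'=x-s\bar v$ gives
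\[
\|Z(x-s\bar v)\|_{L^2(B_\varrho)}\le C_\varrho s_0^{-1}\|Z\|_{L^2(B_\ell(x))},\qquad\ell=\varrho/s_0.
\]
We choose first $\gamma'$ and then $s_0$ small. We then estimate $Z$ by (\ref{int}) with a still smaller $\gamma'$.
\end{Proof}

\end{document}
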